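\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\gap{\operatorname{gap}}
\def\X{\mathcal{X}}
\def\Z{\mathcal{Z}}
\def\R{\mathcal{R}}
\def\H{\mathcal{H}}
\def\S{\mathcal{S}}
\def\T{\mathcal{T}}
\def\eps{\epsilon}

\title{Topological Shadowing of Captures into Resonance: Global Secular Instability in the Planetary Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a star with $n\geq 6$ planets of masses $\mu m_1,\ldots,\mu m_n$, where the mass ratios and the semimajor axes are arbitrary. We prove that, as $\mu\to0$, conservation of angular momentum is the only constraint on the evolution of the Keplerian ellipses. If it prevents the orbits from crossing, then a single solution passes arbitrarily close to any finite sequence of configurations with the given semimajor axes and angular momentum. If it does not, then arbitrarily close to the initial state there starts a solution along which the orbits come arbitrarily close to crossing. In both cases the time is of the optimal order $1/\mu$. Thus Laskar's AMD criterion is necessary as well as sufficient for stability on the secular time scale. The proof combines a topological shadowing theorem for successive captures into resonance with a controllability argument that requires no description of the secular dynamics.
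\end{abstract}

\section{Introduction}

In the planetary problem, $n$ planets with masses of order $\mu$ revolve around a star of unit mass. As long as the orbits stay apart, the semimajor axes are almost constant for exponentially long times \cite{Nek,Nie}. The eccentricities and inclinations vary by quantities of order one over times of order $1/\mu$, the \emph{secular} time scale, and the question of stability is whether they can bring two orbits into contact. By KAM theory there is a set of positive measure on which they cannot \cite{Arn63,Fej}. On the other hand, Arnold expected his mechanism of instability to be present in celestial mechanics \cite{Arn64}, Herman conjectured that non-wandering motions are nowhere dense \cite{Her}, and Laskar found numerically that the orbit of Mercury may reach that of Venus \cite{Las94}.

One constraint is always present: the total angular momentum is conserved. Laskar turned it into the \emph{angular momentum deficit} (AMD) criterion, now used to classify planetary systems \cite{Las00,LP}. A system is AMD-stable if no configuration with the same semimajor axes and angular momentum has crossing orbits. This is clearly sufficient for secular stability. Its use as a dividing line rests on the hypothesis that the dynamics can explore all the configurations that the angular momentum allows. That hypothesis has remained open; see Section 2.1 of \cite{BPL} for a recent discussion.

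Rigorous constructions of unstable motions usually follow Arnold's scheme: find a normally hyperbolic invariant manifold, prove that its stable and unstable manifolds split, and shadow the resulting pseudo-orbits. For restricted problems see \cite{CG,DKRS,FGKR}. For the full planetary problem the closest results are due to Clarke, Fejoz and Guardia. Extending \cite{GL}, they proved a topological shadowing theorem that allows for weak torsion and multiple time scales \cite{CFG1}. They used it to prescribe the eccentricity and inclination of the second of three planets, in a time of order $\mu^{-2}$, when the semimajor axes are widely separated and the two inner planets are highly inclined \cite{CFG2}. In a related regime they also make the outer semimajor axis drift \cite{CFG3}. This approach needs a secular system that can be computed explicitly, whereas for given semimajor axes and given ellipses almost nothing is known about the secular dynamics. Theorems on generic perturbations, such as the analytic one announced in \cite{Gul}, do not apply to this specific and degenerate Hamiltonian.

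The purpose of this paper is to prove the topological form of the above hypothesis for six or more planets. Compared with \cite{CFG2}:
\begin{itemize}
\item The semimajor axes and the initial ellipses are arbitrary, provided the orbits are nested. The mass ratios are arbitrary too, and there is no genericity assumption.
\item All the $4n-3$ secular variables left free by the angular momentum are prescribed simultaneously.
\item The time is of order $1/\mu$, which is optimal.
\end{itemize}
The price is the number of planets: our result does not contain those of \cite{CFG2,CFG3}, which concern three.

We replace homoclinic excursions by \emph{captures into resonance}, whose local and probabilistic theory is due to Neishtadt (see \cite{Nei,NV}, and also \cite{Dol}). We show that long sequences of captures with prescribed durations are realised by true solutions. As in \cite{CFG1,GL} the argument is topological, uses torsion, and needs only $C^0$ bounds on the directions that are ignored. Steering slow variables by switching between fast motions is an idea of \cite{BG,GT}. Using Poincar\'e recurrence to dispense with any knowledge of the uncontrolled dynamics goes back to \cite{Lob} in control theory and to \cite{GLS} in Arnold diffusion. Three-planet resonances near two-planet resonances, which we use for the captures, were identified as a source of chaos in \cite{RHL}.

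\section{Set-up, Assumptions, and Results}

\subsection{Definitions}\label{sec_defs}

Fix $m_1,\ldots,m_n>0$. Let $x_j\in\mathbb{R}^3$ be the position of planet $j$ relative to the star, and let $\mu p_j$ be its barycentric momentum. Newton's equations have the Hamiltonian
\begin{equation}\label{eq_ham}
H=\sum_{j}\left(\frac{|p_j|^2}{2m_j}-\frac{m_j}{|x_j|}\right)+\mu f,\qquad
f=\frac12\Big|\sum_jp_j\Big|^2-\sum_{i<j}\frac{m_im_j}{|x_i-x_j|}.
\end{equation}
A \emph{state} is a point of the phase space at which the $n$ Kepler problems in the first sum are elliptic, with semimajor axes $a_1<\cdots<a_n$. We write $\Lambda_j=m_j\sqrt{a_j}$, $\nu_j=a_j^{-3/2}$ for the mean motion, and $\lambda_j$ for the mean longitude.

Ellipse $j$ is described by $z_j=(\mathbf{c}_j,\mathbf{e}_j)$, where $\Lambda_j\mathbf{c}_j$ is its angular momentum and $\mathbf{e}_j$ is its eccentricity vector, of length $e_j$. The vectors $\mathbf{c}_j\pm\mathbf{e}_j$ are unit vectors, so $z=(z_1,\ldots,z_n)$ belongs to $(S^2\times S^2)^n$. For fixed $a$ this is a symplectic manifold, on which rotations act with moment map
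\[
C=\sum_j\Lambda_j\mathbf{c}_j .
\]
We denote by $X_g$ the Hamiltonian vector field of a function $g$ of $z$. The levels of $C$ are connected, as are the fibres of any moment map of a compact connected group on a compact connected manifold \cite{LMTW}. Where all $e_j<1$, the map $C$ is a submersion unless the ellipses are coplanar circles.

\begin{definition}
With the convention $a_0=e_0=0$, let
\[
\gap=\min_{0\leq j<n}\big(a_{j+1}(1-e_{j+1})-a_j(1+e_j)\big).
\]
A state is \emph{nested} if $\gap>0$. A nested state is \emph{AMD-stable} if $\gap>0$ on the whole level of $C$ containing it, the semimajor axes being fixed. Otherwise it is \emph{AMD-unstable}.
\end{definition}

The equation $\gap=0$ is the crossing condition of \cite{LP}: an aphelion reaches the next perihelion, or the inner planet reaches the star. For fixed $a$ we write $\Z_\delta=\{z:\gap>\delta\}$. This set is connected, as one sees by shrinking the eccentricities.

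\subsection{Statement of Theorems \ref{thm_stable} and \ref{thm_unstable}}

Let $n\geq6$, and let $m_1,\ldots,m_n>0$ be arbitrary.

\begin{theorem}\label{thm_stable}
Let $P_0,\ldots,P_k$ be AMD-stable states with the same semimajor axes and the same total angular momentum, none of which consists of coplanar circles. For every $\eta>0$ there are $T,\mu_0>0$ such that, for each $0<\mu<\mu_0$, there are a solution $P(t)$ of \eqref{eq_ham} and times $0=t_0<\cdots<t_k\leq T/\mu$ with
\[
d\big(P(t_i),P_i\big)<\eta,\qquad i=0,\ldots,k.
\]
\end{theorem}

\begin{theorem}\label{thm_unstable}
Let $P_0$ be a nested, AMD-unstable state. For every $\eta>0$ there are $T,\mu_0>0$ such that, for each $0<\mu<\mu_0$, there are a solution $P(t)$ of \eqref{eq_ham} and a time $0\leq t_1\leq T/\mu$ with
\[
d\big(P(0),P_0\big)<\eta,\qquad \gap\big(P(t_1)\big)<\eta .
\]
\end{theorem}

In both theorems the semimajor axes stay $\eta$-close to those of $P_0$. Call a nested state \emph{secularly stable} if it has a neighbourhood $U$ and there is $\delta>0$ with the following property: for every $T$ and all sufficiently small $\mu$, every solution starting in $U$ satisfies $\gap>\delta$ for $0\leq t\leq T/\mu$.

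\begin{corollary}\label{cor_amd}
A nested state of $n\geq6$ planets is secularly stable if and only if it is AMD-stable.
\end{corollary}

\begin{remark}
The order $1/\mu$ cannot be improved, since $\dot z=O(\mu)$ on each $\Z_\delta$ with $\delta>0$. Theorem \ref{thm_unstable} applies to the mass ratios and orbital elements of the eight planets of the Solar System, because the angular momentum deficit of Jupiter exceeds the angular momentum of Mercury.
\end{remark}

\begin{remark}
We do not estimate $T$, $\mu_0$, or the measure of the set of unstable solutions, so nothing is claimed for the physical value of $\mu$. We do not follow the solutions up to a collision or an ejection, and Herman's conjectures remain open.
\end{remark}

\subsection{Statement of Theorem \ref{thm_shadow}}

Let $\X\subset\mathbb{R}^d$ be open. Suppose we are given real-analytic functions $\omega>0$ and $\rho$ on $\X$, analytic vector fields $X_0$ and $N$ with $N\rho=1$, and an analytic family of vector fields $\Xi(\cdot,\theta)$. The family is $2\pi$-periodic in $\theta_1$ and $\theta_2$, with zero mean. For a constant $M>0$, the \emph{coupling}, consider
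\begin{equation}\label{eq_system}
\dot x=X_0(x)+M\,\Xi(x,\theta)+o(1),\qquad
\dot\theta=\eps^{-1}\omega_\eps(x)\big(1,\rho_\eps(x)\big)+O(1),
\end{equation}
where $\omega_\eps\to\omega$ and $\rho_\eps\to\rho$ in $C^1$ as $\eps\to0$. The error terms are bounded only in the supremum norm, and they may depend on further variables. We assume only that for each initial value in $\X\times\mathbb{R}^2$ we are given a solution, depending continuously on the initial value, as long as $x$ stays in a compact set and the time is bounded.

Put
\[
b=X_0\rho,\qquad X_1=X_0-bN,\qquad S_r=\{\rho=r\}.
\]
The field $X_1$ is tangent to each $S_r$. We make two assumptions.
\begin{enumerate}[{[}{A}1{]}]
\item For rational $r$ and $x\in S_r$, the mean of $\Xi(x,\cdot)$ on the closed line $\theta_2-r\theta_1=\psi$ has the form $F_r(x,\psi)N(x)$.
\item The set $\{b=0\}$ is nowhere dense in $\X$. For rational $r$, the set $Z_r=\{x\in S_r:F_r(x,\cdot)\equiv0\}$ is nowhere dense in $S_r$.
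\end{enumerate}

\begin{definition}
A \emph{free arc} is a piece of orbit of $X_0$. A \emph{captured arc} is a piece of orbit of $X_1$ in some $S_r$ with $r$ rational. A captured arc is \emph{admissible} if $b\neq0$ at its endpoints and there are an open set $O$, a sign $\pm$, and a smooth function $\psi^*$ on $O$ such that:
\begin{itemize}
\item $O$ contains every curve with the same initial point and duration as the arc whose velocity lies in the segment $[X_0,X_1]$;
\item $\pm b\geq0$ on $O$, and $\pm F_r(x,\psi^*(x))<0$ on $O\cap S_r$.
\end{itemize}
A \emph{chain} is a curve made of finitely many free arcs of positive duration, separated by admissible captured arcs.
\end{definition}

Admissibility is an open condition. Since $F_r$ has zero mean in $\psi$, the following holds near any point of $S_r\setminus Z_r$ around which $b$ does not take both signs: every short captured arc with $b\neq0$ at its endpoints is admissible.

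If we move the initial point of a chain, keeping its resonances, the durations of its captured arcs and its total duration, we get another chain. The map from the initial to the final point is a local diffeomorphism, because $X_0$ is transverse to $S_r$ at both ends of each captured arc.

\begin{theorem}\label{thm_shadow}
Assume \emph{[A1]} and \emph{[A2]}. For every chain $\gamma:[0,T]\to\X$ and every $\eta>0$ there is $M>0$ such that any system \eqref{eq_system} with coupling $M$ has, for all small $\eps$, a solution with $|x(\tau)-\gamma(\tau)|<\eta$ on $[0,T]$.
\end{theorem}

\subsection{Heuristic Description of the Proof of Theorems \ref{thm_stable} and \ref{thm_unstable}}

Move the semimajor axes slightly, so that the periods of planets 1 to 4 become commensurable, and so do those of planets 5 and 6. The resonant angle of the pair $(1,2)$ then behaves like a pendulum, which we keep in rotation with action $J$. The averaged Hamiltonian of the ellipses depends on $J$. This dependence is weak, but it does not tend to zero with $\mu$, so $J$ can serve as a control.

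The action $J$ is an adiabatic invariant, and we need a way to change it. We detune planets 3 and 4 by an amount of order $\mu^{1/4}$. Second order averaging then produces a weak three-planet potential, whose resonances with the pendulum are swept by the secular motion. A solution captured in one of them changes its action. The exponent $1/4$ is chosen so that the force of this potential is comparable with the sweeping, and the problem takes the form \eqref{eq_system}.

It remains to show that chains go everywhere. The set that they reach is invariant under both $X_0$ and $X_1$, in both directions of time, by Poincar\'e recurrence. Its boundary must therefore be tangent to the Lie algebra that these fields generate. We exclude such boundaries by potential theory: the gravitational field felt by one planet determines any infinitesimal displacement of the other ellipses. Planets 5 and 6 are needed to exclude hypersurfaces on which the sweeping stops, or on which the three-planet potential degenerates.

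The paper is organised as follows. Theorem \ref{thm_shadow} is proved in Section \ref{sec_shadow}. In Section \ref{sec_coords} we reduce the planetary problem to \eqref{eq_system}. Section \ref{sec_nondeg} contains the non-degeneracy properties of the Newtonian potential that we need. Theorems \ref{thm_stable} and \ref{thm_unstable} are proved in Section \ref{sec_proof}.

\section{Proof of Theorem \ref{thm_shadow}}\label{sec_shadow}

The change of variables $x\mapsto e^{(\rho_\eps-\rho)(x)N}x$ is $C^1$-close to the identity, so we may assume that $\rho_\eps=\rho$. We work in a compact neighbourhood of the chain, and $c,c'$ denote positive constants.

\subsection{Limit Paths}

Along solutions of \eqref{eq_system} the curves $(x,\eps\theta)$ are uniformly Lipschitz. A \emph{limit path} $(x,\Theta)$ is a uniform limit of such curves along a sequence $\eps\to0$. By compactness, an estimate valid for all the limit paths of a family holds, up to $o(1)$, for the solutions themselves. We say that a rational $r$ \emph{can capture} at $x\in S_r$ if $b(x)+MF_r(x,\cdot)$ has a zero.

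\begin{lemma}\label{lem_limit}
Along a limit path $\dot\Theta=\omega(x)(1,\rho(x))$. For almost every $\tau$, either $\dot x=X_0(x)$, or $\dot x=X_1(x)$ and $\rho(x)$ is a rational that can capture at $x$. In particular $\dot\rho\in\{b,0\}$ and $\dot x=X_1+\dot\rho N$.
\end{lemma}

\begin{proof}
Along a subsequence, the measures $d\tau\,\delta_{\theta(\tau)}$ converge to a measure $d\tau\,\pi_\tau$, where each $\pi_\tau$ is a probability measure on the torus. Then $\dot x=X_0+M\int\Xi\,d\pi_\tau$. For any smooth periodic $\phi$, the function $\eps\frac{d}{d\tau}\phi(\theta)$ tends weakly to $0$. Hence $\pi_\tau$ is invariant under the linear flow of slope $\rho(x(\tau))$.

If the slope is irrational, then $\dot x=X_0$. If it is a rational $r$, then $\dot x=X_0+(M\int F_r\,d\pi_\tau)N$ by [A1]. Since $\dot\rho=0$ almost everywhere on $\{\tau:\rho=r\}$, in this case $b+M\int F_r\,d\pi_\tau=0$.
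\end{proof}

If $r$ has denominator $q$, then $F_r$ only involves harmonics of order at least $q$, so
\begin{equation}\label{eq_decay}
|F_r|\leq c'e^{-cq}.
\end{equation}
Thus only finitely many rationals can capture in a region where $|b|$ is bounded below.

\subsection{Passage through One Resonance}

Fix a rational $r$, and put $\psi=\theta_2-r\theta_1$ and $\zeta=(\rho-r)/\sqrt\eps$.

\begin{lemma}\label{lem_pendulum}
Consider solutions and times $\tau_\eps\to\tau_*$ with $x(\tau_\eps)\to x_*\in S_r$.
\begin{enumerate}[(i)]
\item If $(\psi \bmod 2\pi,\zeta)(\tau_\eps)$ converges, then in the time $(\tau-\tau_\eps)/\sqrt\eps$ the pair $(\psi,\zeta)$ converges locally uniformly to a solution of
\begin{equation}\label{eq_pendulum}
\psi'=\omega(x_*)\zeta,\qquad\zeta'=b(x_*)+MF_r(x_*,\psi).
\end{equation}
\item Suppose $b(x_*)>0$. There is $K$ such that, if $\zeta(\tau_\eps)\geq K$, then the limit paths satisfy $\rho>r$ just after $\tau_*$. If $\zeta(\tau_\eps)\leq-K$, they satisfy $\rho<r$ just before $\tau_*$.
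\end{enumerate}
\end{lemma}

\begin{proof}
In the new time $x'=O(\sqrt\eps)$, while $\theta_1$ turns at a speed of order $\eps^{-1/2}$. Averaging over $\theta_1$ gives (i).

For (ii), suppose that $K\sqrt\eps/2\leq|\rho-r|\leq1/K$. One revolution of $\psi$ takes a time of order $\eps/|\rho-r|$. During this time $\rho-r$ changes by a relative amount $O(K^{-2})$, and $\theta_1$ makes at least $cK$ revolutions. So the mean of $\Xi$ over the revolution is $O(1/K)+o(1)$. For large $K$, the function $\rho$ therefore increases at a mean rate of at least $b(x_*)/2$, which gives (ii).
\end{proof}

Now let $\gamma$ have a captured arc in $S_r$ during $[\tau^-,\tau^+]$, where we allow $\tau^-=\tau^+$. Replacing $\theta_2,\rho,N$ by their opposites if necessary, we take the sign in the definition of admissibility to be $+$. We assume that
\begin{equation}\label{eq_barrier}
b(x)+MF_r(x,\psi^*(x))<0\quad\text{on }O\cap S_r .
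\end{equation}

Fix $\tau^\circ<\tau^-$ close to $\tau^-$, and consider a limit path that is close to $\gamma$ at time $\tau^\circ$. It moves freely until it reaches $S_r$, since no other rational can capture near $\gamma(\tau^-)$. The value of $\Theta_2-r\Theta_1$ at that moment is a smooth function $\Psi$ of $(x,\Theta)(\tau^\circ)$, which we call the \emph{arrival phase}.

The path stays in $O$ until a fixed time $\tau^\bullet>\tau^+$, so $\rho$ is nondecreasing along it. The derivative of $\Theta_2-r\Theta_1$ is $\omega(\rho-r)$. Hence $\Psi$ is the minimum of $\Theta_2-r\Theta_1$ on $[\tau^\circ,\tau^\bullet]$.

An \emph{arc of solutions} is a continuous one-parameter family of solutions. Arcs $\Gamma_\eps$ are \emph{spread} if the oscillation of $\Psi(x(\tau^\circ),\eps\theta(\tau^\circ))$ along $\Gamma_\eps$ is bounded below independently of $\eps$.

\begin{lemma}\label{lem_passage}
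Suppose the arcs $\Gamma_\eps$ are spread, and close enough to $\gamma$ at time $\tau^\circ$. Then we can choose in $\Gamma_\eps$:
\begin{enumerate}[(i)]
\item a solution whose limit paths stay in $S_r$ from their arrival until $\tau^\bullet$;
\item a solution whose limit paths leave $S_r$ at the moment they reach it.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The minimum of $\psi-\psi^*(x)$ over $[\tau^\circ,\tau^\bullet]$ is a continuous function on $\Gamma_\eps$, equal to $(\Psi+o(1))/\eps$. Its oscillation tends to infinity, so we can choose a solution for which it belongs to $2\pi\mathbb{Z}$.

Suppose a limit path of these solutions leaves $S_r$ before $\tau^\bullet$. Then the minimum is attained at interior times $\tau_\eps$, at which $\dot\psi=O(1)$ and so $\zeta\to0$. By Lemma \ref{lem_pendulum}(i), some solution of \eqref{eq_pendulum} has a minimum of $\psi$ at $\psi^*(x_*)$. But $\psi''<0$ there by \eqref{eq_barrier}, a contradiction.

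(ii) Let $\psi^\circ$ be a minimum point of a primitive of $F_r(\gamma(\tau^-),\cdot)$. For $x\in S_r$ near $\gamma(\tau^-)$,
\[
\int_{\psi^\circ}^{\psi}\big(b(x)+MF_r(x,\cdot)\big)\geq c\,(\psi-\psi^\circ)\quad\text{for all }\psi\geq\psi^\circ .
\]
By conservation of energy, a solution of \eqref{eq_pendulum} through $(\psi^\circ,\zeta)$ with $\zeta\leq0$ has $\zeta\to-\infty$ in the past. If $\zeta=0$, it also has $\zeta\to+\infty$ in the future.

Take a short time interval beginning at $\tau^\circ$ and containing $\tau^-$ in its interior. As in (i), choose a solution for which the minimum of $\psi$ on this interval is $\psi^\circ$ modulo $2\pi$. Let it be attained at $\tau_\eps$, and pass to a subsequence with $\tau_\eps\to\tau_*$. The limit path lies in $S_r$ at time $\tau_*$, and $\zeta(\tau_\eps)\leq o(1)$.

By Lemma \ref{lem_pendulum}(i), we have $\zeta\leq-K$ at a time $\tau_\eps-O(\sqrt\eps)$. By Lemma \ref{lem_pendulum}(ii), $\tau_*$ is therefore the arrival time. In particular $\tau_\eps$ is an interior time, so $\zeta(\tau_\eps)\to0$. Then $\zeta\geq K$ at a time $\tau_\eps+O(\sqrt\eps)$, and the limit path leaves $S_r$ at time $\tau_*$.
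\end{proof}

\subsection{Construction of Long Sequences of Captures}

\subsubsection{Step 1: a generic chain}

The free orbits that meet some $Z_r$ form a null set, by [A2]. So do those that contain a point where $b=0$ and $\rho$ is not Diophantine. Indeed, by Sard's theorem almost every free orbit meets $\{b=0\}$ only along hypersurface strata, and transversally. On such a stratum $\rho$ is a submersion, since $X_0\rho=0$ and $d\rho\neq0$.

After moving the initial point slightly, we may thus assume that the free arcs of $\gamma$ avoid all the $Z_r$. We may also assume that $b$ has finitely many zeros on them, at each of which $\rho$ takes a Diophantine value $\rho_*$. Near such a zero $|\rho-\rho_*|\leq c'|b|$ along the arc, by analyticity. Hence, on the free arcs,
\begin{equation}\label{eq_dioph}
|\rho-r|+|b|\geq c\,q^{-c'}
\end{equation}
for every rational $r$ with denominator $q$.

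\subsubsection{Step 2: choice of the coupling}

Let $\tau_0$ be a small number, depending only on the compact neighbourhood of the chain, to be fixed in \eqref{eq_torsion}. Mark finitely many times at which the free arcs cross rational levels of $\rho$, so that every time interval of length $\tau_0$ contains a marked time or meets a captured arc.

Choose $M$ so large that \eqref{eq_barrier} holds, with the appropriate sign, for every captured arc (shrinking $O$), and so that $b+MF_r$ changes sign at every marked time. By avoiding countably many values of $M$, we also ensure that $0$ is not an extreme value of $b+MF_r$ at any crossing of a rational level.

By \eqref{eq_decay} and \eqref{eq_dioph}, there are finitely many crossings at which the corresponding rational can capture. We regard each of them as a captured arc of zero duration, which satisfies \eqref{eq_barrier} with a constant $\psi^*$. Let $[\tau_i^-,\tau_i^+]$ and $r_i$ be the time intervals and resonances of all the captured arcs, in order. Then $\tau_{i+1}^--\tau_i^+\leq\tau_0$.

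On a compact time interval disjoint from all of them, limit paths near $\gamma$ satisfy
\begin{equation}\label{eq_flight}
|\dot x-X_0(x)|\leq c'|x-\gamma|^2 .
\end{equation}
To see this, suppose that $r$ can capture at $x$ and that $|b(x)|>|x-\gamma(\tau)|^2$. By \eqref{eq_decay}, the sum $|\rho-r|+|b|$ at $\gamma(\tau)$ is exponentially small in $q$. So \eqref{eq_dioph} bounds $q$. The finitely many remaining rationals cannot capture on this part of $\gamma$, and hence cannot capture near it.

\subsubsection{Step 3: induction}

Give $\gamma$ the phase $\Theta$ defined by $\dot\Theta=\omega(1,\rho)$ and $\Theta(0)=0$. Let $\tau_i^\circ$ and $\Psi_i$ be the time and the arrival phase associated above with the $i$-th captured arc. We prove the following statement by induction on $i$.

\medskip\noindent\emph{For every $\eta>0$ there are arcs $\Gamma_\eps$ that are spread with respect to $\Psi_i$, and along which $(x,\eps\theta)$ is $\eta$-close to $(\gamma,\Theta)$ on $[0,\tau_i^\circ]$.}

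\medskip For $i=1$, take the solutions with $x(0)=\gamma(0)$, $\theta_1(0)=0$ and $0\leq\eps\theta_2(0)\leq\eta/2$. By \eqref{eq_flight} their limit paths follow $\gamma$.

Assume the statement for $i$, and drop the index $i$. For small $u\geq0$, let $\gamma_u$ be the curve obtained from $\gamma$ by prolonging the captured arc by a time $u$ and then moving freely. Fix $\tau'\in(\tau^+,\tau^\bullet)$ so close to $\tau^+$ that $\upsilon=\rho(\gamma(\tau'))-r$ is small.

Consider a limit path of $\Gamma_\eps$ with $r<\rho(\tau')\leq r+\upsilon$. Since $\dot x=X_1+\dot\rho N$, from its arrival until $\tau'$ it stays $O(\eta+\upsilon)$-close to the prolonged captured arc. In a fixed time interval around $\tau^+$ the function $b$ is bounded below along this path, and no rational in $(r,r+\upsilon]$ can capture there. In that interval the path is therefore free once it has left $S_r$. As $\rho$ gains at most $\upsilon$, the path leaves $S_r$ at a time $\tau^++u$ with $u\geq-O(\eta)$, and it is $O(\eta)$-close to $\gamma_{\max(u,0)}$.

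It follows that the solution of Lemma \ref{lem_passage}(ii) has $\rho(\tau')\geq r+\upsilon-O(\eta)$ in the limit, while that of Lemma \ref{lem_passage}(i) has $\rho(\tau')\to r$. Given a small $\eta'>0$, choose $\eta\leq\eta'^2$. By continuity, $\Gamma_\eps$ has a sub-arc along which $\rho(x(\tau'))$ runs from $\rho(\gamma_{\eta'}(\tau'))$ to $\rho(\gamma_{2\eta'}(\tau'))$ without leaving the interval between these values. By the previous paragraph and \eqref{eq_flight}, each limit path of this sub-arc is $O(\eta'^2)$-close, up to time $\tau_{i+1}^\circ$, to some $\gamma_u$ with $\eta'\leq u\leq2\eta'$. The endpoints of the sub-arc correspond to $u=\eta'$ and $u=2\eta'$.

It remains to check that the new arcs are spread, and this is where torsion enters. Prolonging the capture displaces the point by $X_1-X_0=-bN$, and $N\rho=1$. Therefore
\begin{equation}\label{eq_torsion}
\begin{split}
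\frac{d}{du}\Big|_{u=0}\Psi_{i+1}(\gamma_u)
&=\int_{\tau_i^+}^{\tau_{i+1}^-}d\big(\omega(\rho-r_{i+1})\big)\cdot De^{(\tau-\tau_i^+)X_0}(-bN)(\gamma(\tau_i^+))\,d\tau\\
&=-b(\gamma(\tau_i^+))\int_{\tau_i^+}^{\tau_{i+1}^-}\big(\omega+O(\tau_0)\big)\,d\tau ,
\end{split}
\end{equation}
which is nonzero if $\tau_0$ is small. So the oscillation of $\Psi_{i+1}$ along the sub-arc is at least $c\eta'-O(\eta'^2)>0$. This proves the statement for $i+1$, with $O(\eta')$ in place of $\eta$.

After the last captured arc, the same argument gives solutions that stay close to $\gamma$ up to time $T$. This concludes the proof of Theorem \ref{thm_shadow}.

\section{Coordinates and Estimates}\label{sec_coords}

\subsection{The Model}\label{sec_model}

After an arbitrarily small change of the semimajor axes, we may assume the following.
\begin{enumerate}[{[}{B}1{]}]
\item The mean motions $\nu_1,\ldots,\nu_4$ are commensurable, and so are $\nu_5,\nu_6$. Every other ratio $\nu_i/\nu_j$ is Diophantine.
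\item The vector $\nu$ has no resonance of order less than a prescribed number.
\end{enumerate}
By homogeneity we may also assume that $\nu_1,\ldots,\nu_4$ are integers. Let $L$ be their product.

Let $x_j(t),p_j(t)$ be the Keplerian motion on ellipse $j$. The \emph{secular Hamiltonian} is, up to sign,
\[
V_0(z)=\sum_{i<j}m_im_j\big\langle|x_i-x_j|^{-1}\big\rangle,
\]
where the mean is over both longitudes. For a commensurable pair $i<j$, take the mean over $t$ of
\[
\frac{m_im_j}{|x_i(t)-x_j(t+s)|}-p_i(t)\cdot p_j(t+s)
\]
and subtract its mean over $s$. The result is the \emph{resonant potential} $V_{ij}(s)=\sum_m\widehat V_{ij}(m)e^{ims}$. It is analytic in $(s,z_i,z_j)$ as long as the two ellipses are non-degenerate and disjoint. A change of the origins of the longitudes only translates $s$.

Put $\kappa_j=3a_j/m_j$, $\kappa=\kappa_1+\kappa_2$, and $\beta_j=\kappa_j/\kappa$ for $j=1,2$. A rotation of the pendulum $\frac12\kappa p^2+V_{12}(s)$ with $p>0$ has as its action $J$ the mean of $p$ over $s$. Denote its energy by $\alpha_{12}(J,z)$, its frequency by $\Omega=\partial_J\alpha_{12}$, and its angle variable by $\theta_1$. Then $s=\theta_1+g(\theta_1)$ with $g$ periodic, and $\partial_J\Omega>0$. Define $\alpha_{56}(J',z)$ in the same way.

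The function $\alpha_{12}-\frac12\kappa J^2$ is analytic in $1/J$ and vanishes at $J=\infty$. Expanding the square root that defines $J$ in inverse powers of the energy, we see that a tangent vector annihilates all the functions $\alpha_{12}(J,\cdot)$ if and only if it annihilates all the moments $\int V_{12}^k\,ds$. The same holds for the pair $(5,6)$.

Next let $q\in\mathbb{R}^n$, regard $V_{ij}$ as the function $V_{ij}(q_j-q_i)$, and put $V_{ji}=V_{ij}$. Let $w=(0,0,1,-1,0,\ldots,0)$, and let $\langle\cdot\rangle_w$ be the mean along the lines $q+tw$. The \emph{three-planet potential} is
\begin{equation}\label{eq_W}
W=\frac12\sum_{i\leq4}\kappa_i\big\langle U_i^2\big\rangle_w,\qquad
U_i=\sum_{j\leq4,\;w_j\neq w_i}\frac{V_{ij}}{w_i-w_j}.
\end{equation}
Put $s=q_2-q_1$ and $\psi_j=\frac12(q_3+q_4)-q_j$ for $j=1,2$. Expanding the squares gives
\[
W=W_0(s)+\sum_{j=1,2}\ \sum_{m\in\mathbb{Z}}\widehat W_j(m)e^{2im\psi_j},
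\]
where
\begin{equation}\label{eq_What}
\widehat W_j(m)=-\kappa_j\widehat V_{j3}(m)\widehat V_{j4}(m)+\frac{\kappa_3}{2}\widehat V_{j3}(2m)\widehat V_{34}(m)+\frac{\kappa_4}{2}\widehat V_{j4}(2m)\widehat V_{34}(-m).
\end{equation}
Let $\varphi=\psi_2+\beta_2s$. The linear forms $s$, $\varphi$ and $q_6-q_5$ vanish on $w$, and they are mutually orthogonal for the quadratic form $\sum\kappa_jy_j^2$. Let $\kappa'$ be the square of the norm of $\varphi$. With $\theta_2=\varphi-\beta_2\theta_1$ we have
\[
\psi_1=\theta_2+\theta_1+\beta_1g(\theta_1),\qquad\psi_2=\theta_2-\beta_2g(\theta_1),
\]
so $W$ becomes a $2\pi$-periodic function of $\theta$, depending on $J$ and $z_1,\ldots,z_4$.

Fix $\delta>0$. Take $J_0$ so large that all actions greater than $J_0-1$ correspond to rotations, for both pairs, throughout $\Z_{\delta/2}$. Fix $J'>J_0$. On
\[
\X=\{(J,I,z):J>J_0,\ I>0,\ z\in\Z_{\delta/2}\}
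\]
define
\begin{gather*}
\alpha=V_0+\alpha_{12}(J,\cdot)+\alpha_{56}(J',\cdot),\qquad E=\alpha+\tfrac12\kappa'I^2,\\
X_0=X_\alpha,\qquad\omega=\Omega,\qquad\rho=\kappa'I/\Omega-\beta_2,\\
\Xi=-(\partial_{\theta_1}W-\beta_2\,\partial_{\theta_2}W)\,\partial_J-\partial_{\theta_2}W\,\partial_I .
\end{gather*}
The derivative of $\rho$ along $\Omega\,\partial_I-\kappa'I\,\partial_J$ is positive, and we let $N$ be the multiple of this field with $N\rho=1$. Both $X_0$ and $N$ preserve $E$ and $C$. Each $S_r$ with $r>-\beta_2$ is a graph over the variables $(J,z)$.

Let $W_r(\psi)$ be the mean of $W$ on the line $\theta_2-r\theta_1=\psi$. The mean of $\Xi$ on this line is $W_r'\,((r+\beta_2)\partial_J-\partial_I)$, which on $S_r$ is a multiple of $N$. So [A1] holds, and $Z_r$ is the subset of $S_r$ on which $W_r$ is constant. This condition does not involve $z_5,\ldots,z_n$.

The angles $\theta$ depend on the origins of the longitudes, but $X_0$, $N$, $\rho$ and $Z_r$ are globally defined. Given a chain, we can choose the vertical direction so that no $\mathbf{c}_j$ points downwards along it. The Poincar\'e variables $(\Lambda,\lambda,z)$ are then canonical coordinates near the chain.

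\subsection{Reduction to the Model}

\begin{proposition}\label{prop_nf}
Let $M>0$ and $\mu=\eps^2$. Over a compact subset of $\X$ covered by Poincar\'e variables, there is a family of solutions of \eqref{eq_ham} which, in the time $\tau=\mu t$ and in suitable variables $x=(J,I,z)$ and $\theta$, is a system of the form \eqref{eq_system}. Along these solutions the osculating ellipses are $o(1)$-close to $z$, and the semimajor axes are $o(1)$-close to $a$.
\end{proposition}

\begin{proof}
\emph{Step 1: non-resonant harmonics.} Let $h(\Lambda)=-\sum m_j^3/2\Lambda_j^2$ be the Keplerian Hamiltonian and put $R=(M\eps)^{-1/2}$. Let $\Lambda^\eps$ be the point at which the mean motions are $\nu_j(1+\eps Rw_j)$. We work in the region $|\Lambda-\Lambda^\eps|=O(\eps)$.

Each term of $f$ involves at most two planets. By [B1], its harmonics with $k\cdot\nu\neq0$ and $|k|\leq\log^2\mu$ satisfy $|k\cdot h'(\Lambda)|\geq c|k|^{-c'}$ in this region. The harmonics with $|k|>\log^2\mu$ sum to $O(\mu^2)$ in every $C^\ell$ norm. One step of averaging, by a transformation $O(\mu)$-close to the identity, therefore removes all the harmonics with $k\cdot\nu\neq0$, up to a remainder $O(\mu^2)$.

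Put $q_j=\lambda_j/\nu_j-t$ and $y_j=-\nu_j(\Lambda_j-\Lambda_j^\eps)/\eps$, and orient the symplectic form in $z$ so that $X_{V_0}$ is the secular vector field. In the time $\eps t$, the equations are Hamiltonian for the bracket $\{\,,\}_{q,y}+\eps\{\,,\}_z$, with Hamiltonian
\[
K=R\,w\cdot y+\frac12\sum_j\kappa_jy_j^2+V_0+V_{12}+V_{56}+\widetilde V+\eps K_1+O(\eps^2).
\]
Here $\widetilde V=V_{13}+V_{14}+V_{23}+V_{24}+V_{34}$, and the remainder depends on time. The function $K_1$ is a sum of terms, each depending on $z$ and on $y_i,y_j,q_j-q_i$ for a single pair, and on $q_j-q_i$ only if the pair is commensurable. From now on all coefficients are evaluated at $\Lambda^\eps$. They differ from their limits by $O(\eps^{1/2})$ in every $C^\ell$ norm.

\emph{Step 2: the detuned harmonics.} The function $\widetilde V$ is periodic with zero mean along $w$. Let $\chi$ be the solution of $w\cdot\partial_q\chi=\widetilde V$ with zero mean. Then $\partial_{q_i}\chi=U_i$. The canonical transformation generated by $\chi/R$ replaces $y$ by $y-U/R$, up to errors $O(\eps/R)$. It cancels $\widetilde V$ and adds to $K$ the terms
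\[
-\frac1R\sum_i\kappa_iy_iU_i+\frac1{2R^2}\sum_i\kappa_iU_i^2+O(\eps/R).
\]
The first of them has zero mean along $w$, and it is removed by a generator of order $R^{-2}$ with zero mean. This creates a term of order $R^{-2}$, again with zero mean, and terms of order $R^{-3}$. A third generator, of order $R^{-3}$, replaces the terms of orders $R^{-2}$ and $\eps$ by their means. Since $R^{-2}=M\eps$, we get
\[
K=R\,w\cdot y+\frac12\sum_j\kappa_jy_j^2+V_0+V_{12}+V_{56}+\eps\big(MW+\langle K_1\rangle_w\big)+O(\eps^{3/2}),
\]
with the remainder bounded in $C^1$.

\emph{Step 3: adiabatic variables.} Complete $s$, $\varphi$ and $q_6-q_5$ to an orthogonal system of linear coordinates, and let $I$ be the momentum conjugate to $\varphi$. The momenta conjugate to the additional coordinates vary by $O(\eps^{1/2})$ when $\tau$ is bounded. We set them, and these coordinates, equal to $0$ initially. Introduce the action-angle variables $(J,\theta_1)$ and $(J',\theta')$ of the two pendula. In the time $\tau$,
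\[
\dot\theta_1=\Omega/\eps+O(1),\qquad\dot\varphi=\kappa'I/\eps+O(1),\qquad
\dot z=X_{V_0}+X_{V_{12}}+X_{V_{56}}+o(1).
\]
The mean of $d_zV_{12}$ over $\theta_1$ is $d_z\alpha_{12}$, and similarly for the other pair.

The term $MW$ contributes $M\Xi$ to $(\dot J,\dot I)$. Up to $o(1)$, the only other contributions to $\dot J$ are $-\partial_{\theta_1}\langle K_1\rangle_w$ and
\[
d_zJ\cdot\dot z=\Omega^{-1}\big(d_zV_{12}-d_z\alpha_{12}\big)\big(X_{V_0}+X_{V_{12}}\big).
\]
The field $X_{V_{56}}$ drops out here, because it does not move planets 1 and 2. Both contributions depend on the single angle $\theta_1$. Both have zero mean, the second by skew-symmetry of the Poisson bracket. Likewise $\dot J'$ is, up to $o(1)$, a function of $\theta'$ with zero mean.

A term with zero mean that depends on one rapidly rotating angle is removed, up to $O(\eps)$, by adding a correction of order $\eps$ to the slow variables. After these corrections $J'$ is constant up to $o(1)$, and $(x,\theta)$ satisfies \eqref{eq_system}.
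\end{proof}

\section{Non-Degeneracy of the Newtonian Potential}\label{sec_nondeg}

\subsection{The Resonant Potential of a Pair}

We extract information from the singularities at crossings, in the spirit of Poincar\'e's study of the perturbing function.

\begin{lemma}\label{lem_crossing}
Suppose that the ellipses of a commensurable pair meet at a point where their velocities $v_i,v_j$ are not parallel. For nearby configurations and near the corresponding value of $s$, this crossing contributes to $V_{ij}$ a singular term
\begin{equation}\label{eq_log}
-A(s,z)\log\big((s-s_0(z))^2+\sigma(z)^2\big),
\end{equation}
where $A$, $s_0$ and $\sigma$ are analytic. At the crossing, $A$ is a positive constant divided by $|v_i-v_j|$. If $d$ is the signed distance between the ellipses near this point, then $\sigma\sim d\,|v_i-v_j|/|v_i\times v_j|$ as $d\to0$. If there is no other crossing and $\sigma>0$ is small, then
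\begin{equation}\label{eq_fourier}
|\widehat V_{ij}(m)|\sim c\,e^{-m\sigma}/m,\qquad c>0,
\end{equation}
as $m\to\infty$ through the multiples of the fundamental frequency.
\end{lemma}

\begin{proof}
By the Morse lemma there is an analytic change of variable $t\mapsto u$ for which $|x_i(t)-x_j(t+s)|^2=u^2+D(s,z)$. The local contribution to the integral over $t$ is then an analytic multiple of $-\log D$, plus an analytic function.

The function $D$ has a nondegenerate minimum in $s$, with value $d^2$. At the crossing its second derivative is $2|v_i\times v_j|^2/|v_i-v_j|^2$. By the Weierstrass preparation theorem, $D$ is a unit times $(s-s_0)^2+\sigma^2$, with $\sigma$ as stated. Finally, \eqref{eq_fourier} follows by moving the contour of integration past the logarithmic branch point.
\end{proof}

In particular $V_{ij}\not\equiv0$ for an open dense set of nested pairs.

\begin{lemma}\label{lem_pair}
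If the order of the resonance of the pair $(1,2)$ is large enough, then outside a proper analytic set of nested pairs the only tangent vectors annihilating all the functions $\alpha_{12}(J,\cdot)$ are the infinitesimal rotations. The required order is locally uniform in $(a_1,a_2)$. The same holds for the pair $(5,6)$.
\end{lemma}

\begin{proof}
Write $V=V_{12}$, regarded as a function on the circle given by its fundamental period. We work on the five-dimensional space of non-coplanar pairs modulo rotations.

\emph{Step 1: a double crossing.} The two ellipses meet at both nodes when they have the same semi-latus rectum $p$ and the same value $\xi$ of $e_j\cos\omega_j$, where $\omega_j$ is the argument of the perihelion measured from the common node. This locus has coordinates $p$, $\xi$ and the mutual inclination $\iota$. We take the sheet where
\[
\eta_j=e_j\sin\omega_j=(1-p/a_j-\xi^2)^{1/2}>0 .
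\]
Let $A_\pm$, $s_\pm$, $\sigma_\pm$ be the data of Lemma \ref{lem_crossing} at the two nodes, with $A_\pm$ evaluated at $s_\pm$. The locus is $\{\sigma_+=\sigma_-=0\}$, and $d\sigma_\pm$ are independent on it. At the two nodes
\[
p\,|v_1-v_2|^2=(\eta_1-\eta_2)^2+2(1-\cos\iota)(1\pm\xi)^2 .
\]
The difference $s_+-s_-$ is, up to sign, the difference between the two times of flight from one node to the other. It does not depend on $\iota$, and at $\xi=0$ it equals
\[
\Delta(p)=p^{3/2}\int_{-\pi/2}^{\pi/2}\Big((1+e_1\cos v)^{-2}-(1+e_2\cos v)^{-2}\Big)\,dv,\qquad e_j=\sqrt{1-p/a_j}.
\]
The above formula for $|v_1-v_2|$ shows that the five functions $\sigma_\pm$, $A_\pm$, $s_+-s_-$ are independent wherever $\xi=0$ and $\Delta'(p)\neq0$.

Now $\Delta>0$, and $\Delta\to0$ as $p\to0$. So there is an interval on which $\Delta'\neq0$, and over which $\Delta$ varies by an amount that is locally bounded below in $(a_1,a_2)$. The period of $V$ is small when the order of the resonance is large. Hence there is a point $z^*$ of the locus at which the five functions are independent and $s_+=s_-$ on the circle.

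Orient $\sigma_\pm$ so that they are positive when ellipse 2 is the outer one at the node. The quadrant $\{\sigma_\pm>0\}$ near $z^*$ is joined to the nested pairs through disjoint ellipses: decrease $e_2$ to $0$, and then $e_1$. Suppose the lemma is false. By analyticity, at each point of the quadrant there is then a unit vector $Y$ that annihilates all the moments of $V$.

\emph{Step 2: critical points.} For such a vector, $\int\phi(V)\,YV\,ds=0$ for every continuous function $\phi$. So for every regular value $v$,
\[
\sum_{V(s)=v}\frac{YV(s)}{|V'(s)|}=0 .
\]
Consider a nondegenerate critical point of $V$ that is the only critical point on its level. The roots far from it contribute an analytic function of $v$. This function vanishes on one side of the critical value, and hence on both sides. The two roots $s_l,s_r$ near the critical point therefore satisfy
\begin{equation}\label{eq_roots}
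\frac{YV}{V'}(s_l)=\frac{YV}{V'}(s_r).
\end{equation}
In particular $YV=0$ at the critical point. By analytic continuation, \eqref{eq_roots} persists as long as $V'\neq0$ at both roots.

\emph{Step 3: the two peaks.} Fix a point $z$ of the locus near $z^*$ with $s_+\neq s_-$. Approach it from the quadrant, in such a way that the two peaks of $V$ have different heights. The mean subtracted in the definition of $V$ has bounded derivatives in the quadrant. Near either peak put $s=s_\pm+\sigma_\pm u$. For bounded $u$, \eqref{eq_log} gives
\[
V=\mathrm{const}-A_\pm\log(1+u^2)+o(1)
\]
in $C^2$. Up to a multiple of $V'$, which does not affect \eqref{eq_roots}, it also gives
\[
YV=\mathrm{const}-YA_\pm\log(1+u^2)-\frac{2A_\pm}{1+u^2}\frac{Y\sigma_\pm}{\sigma_\pm}+o\Big(1+\Big|\frac{Y\sigma_\pm}{\sigma_\pm}\Big|\Big).
\]
The two roots are asymptotically opposite in $u$, and \eqref{eq_roots} says that $YV$ takes asymptotically opposite values at them. The functions $1$, $\log(1+u^2)$ and $(1+u^2)^{-1}$ are even and linearly independent. So their three coefficients tend to $0$. In the limit we obtain a unit vector $Y$ at $z$ with $YA_\pm=Y\sigma_\pm=0$.

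\emph{Step 4: the valley.} Let $d=|s_+-s_-|$, which is small. Between the peaks $V$ has a single, nondegenerate minimum $s_m$. Its value is of order $|\log d|$, and no other critical point has this value. So $YV(s_m)=0$. In the limit of Step 3, \eqref{eq_log} and $V'(s_m)=0$ give
\[
YV(s_m)=\frac{2A_+\,Y(s_+-s_-)}{s_m-s_+}+O(|\log d|).
\]
Thus $Y(s_+-s_-)=O(d|\log d|)$. Letting $z\to z^*$, we get a unit vector at $z^*$ that annihilates the five independent functions. This is a contradiction.
\end{proof}

From now on we assume, using [B2], that Lemma \ref{lem_pair} applies to both pairs.

\subsection{Absence of Invariant Hypersurfaces}

\begin{lemma}\label{lem_probe}
Let $z$ be nested. Let $Y$ be a tangent vector at $z$ whose component $Y_j$ is zero. Suppose that $YV_0$, as a function of $z_j$ in some open set, is invariant under the rotation of the perihelion of planet $j$ in its orbital plane. Then $Y=0$.
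\end{lemma}

\begin{proof}
Up to a constant term and a constant factor, $YV_0$ is the time average along ellipse $j$ of
\[
u(x)=\sum_{i\neq j}m_i\,Y_i\big\langle|x-x_i|^{-1}\big\rangle .
\]
This function is locally integrable, and harmonic off the other ellipses. In the spherical shell between the two neighbours of planet $j$, expand it in spherical harmonics as $u=\sum_\ell(|x|^\ell A_\ell+|x|^{-\ell-1}B_\ell)$.

By analyticity, the hypothesis holds for all ellipses with semimajor axis $a_j$ in this shell. Fix the eccentricity $e$ and let the orientation of the ellipse vary in $SO(3)$. Different degrees $\ell$ belong to inequivalent representations, so the hypothesis holds for each degree separately. Let $v$ be the true anomaly, and let $A_\ell^m,B_\ell^m$ be the Fourier coefficients of $A_\ell,B_\ell$ on the unit circle of the orbital plane. For $m\neq0$ and all orientations we obtain
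\[
\big\langle|x|^\ell e^{imv}\big\rangle A_\ell^m+\big\langle|x|^{-\ell-1}e^{imv}\big\rangle B_\ell^m=0 .
\]
When $\ell-m$ is even and $|m|\leq\ell$, the $m$-th coefficient of a nonzero harmonic of degree $\ell$ does not vanish for all orientations.

The second average is proportional to $\int_0^{2\pi}(1+e\cos v)^{\ell-1}e^{imv}dv$. This vanishes for $m=\ell\geq1$, and it is positive for $m=\ell-2\geq1$ and $e>0$. For $m=\ell$, the first average is a polynomial in $e$ that is nonzero at $e=1$. Taking $m=\ell$ gives $A_\ell=0$ for $\ell\geq1$. Taking $m=\ell-2$ then gives $B_\ell=0$ for $\ell\geq3$.

The expansion of $u$ is thus finite. By unique continuation, $u$ extends harmonically across each ellipse. But near ellipse $i$, the distribution $\Delta u$ is a nonzero multiple of the variation under $Y_i$ of the time measure on that ellipse. The first and second moments of this measure determine the ellipse to first order. Hence $Y_i=0$ for all $i$.
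\end{proof}

We shall use the following consequence.

\begin{corollary}\label{cor_cylinder}
Divide the planets into two nonempty groups. Let $G$ and $g_1$ be functions of the first group, and let $g_2$ be a function of the second. If $dG\neq0$, then $X_{V_0+g_1+g_2}$ is not tangent to any open piece of the hypersurface $\{G=0\}$.
\end{corollary}

\begin{proof}
Otherwise $X_GV_0=-X_Gg_1$ on that piece, so $X_GV_0$ does not depend on the second group. Lemma \ref{lem_probe} then gives $X_G=0$.
\end{proof}

We recall two facts about a Lie algebra of analytic vector fields (see \cite{Jur}). By the theorem of Hermann and Nagano, its span at each point is the tangent space to the orbit of the point under the local flows, and the dimension of the span is constant along orbits. By Chow's theorem, if the span is the tangent space to an invariant submanifold, then short pieces of orbits of the generators reach a neighbourhood of the point in that submanifold.

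\begin{lemma}\label{lem_lie}
Let $(i,j)$ be $(1,2)$ or $(5,6)$. Let $g$ be a rotation-invariant analytic function on $\Z_{\delta/2}$ that does not depend on $z_i,z_j$. Let $\mathfrak{g}$ be the Lie algebra generated by $X_{V_0+g}$ and the Hamiltonian vector fields of all the functions $\alpha_{ij}(J,\cdot)$. Outside an analytic set of codimension at least two, $\mathfrak{g}$ spans $\ker dC$ and has rank $4n-3$.
\end{lemma}

\begin{proof}
Call a pair $(z_i,z_j)$ \emph{regular} if it is outside the exceptional set of Lemma \ref{lem_pair} and $e_ie_j\neq0$. At a point whose pair is regular, let $Y$ annihilate all the Hamiltonians of $\mathfrak{g}$. We claim that $Y$ is an infinitesimal rotation. This will show that the rank is $4n-3$ there.

By Lemma \ref{lem_pair}, after subtracting a rotation we have $Y_i=Y_j=0$. The same lemma shows that the fields of the $\alpha_{ij}(J,\cdot)$ span the tangent space to the level of the angular momentum of the pair. These fields commute with $Y$, so all the iterated derivatives of $Y(V_0+g)$ along them vanish at our point. By analyticity, $YV_0$ is locally constant on that level.

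On the level, $z_i$ ranges over an open set, because $z_j\mapsto\mathbf{c}_j$ is a submersion when $e_j\neq0$. The perihelion of planet $i$ can be rotated without changing anything else. The part of $YV_0$ that depends on $z_i$ does not involve $z_j$. So Lemma \ref{lem_probe} gives $Y=0$, proving the claim.

The set where the rank is smaller is analytic and invariant under $X_{V_0+g}$, and all its pairs are non-regular. If it contained a hypersurface, this would be locally of the form $\{G(z_i,z_j)=0\}$, contradicting Corollary \ref{cor_cylinder}.
\end{proof}

We apply this to the model. On a level of $E$ we can use the coordinates $(J,z)$, in which $N$ is a nonvanishing multiple of $\partial_J$. The Lie algebra generated by $X_0$ and $\partial_J$ contains the fields of all the functions $\partial_J^k\alpha$. By analyticity in $J$, up to and including $J=\infty$, their brackets have the same span as the algebra $\mathfrak{g}$ of Lemma \ref{lem_lie} with $(i,j)=(1,2)$ and $g=\alpha_{56}(J',\cdot)$. Consequently:
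\begin{equation}\label{eq_rank}
\text{$X_0$ and $N$ generate the tangent space to the level of $(E,C)$ outside $\S$,}
\end{equation}
where $\S\subset\X$ is an analytic set of codimension at least two, defined by conditions on $z$ alone.

\begin{lemma}\label{lem_sweep}
The function $b/I$ depends only on $(J,z)$, does not depend on $J'$, and vanishes on no open set. For all but countably many $J'$, the analytic set $\T$ of points whose free orbit lies in $\{b=0\}$ has codimension at least two.
\end{lemma}

\begin{proof}
We have $b=\kappa'I\,\Omega^{-2}X_\Omega(V_0+\alpha_{12})$, which gives the first two assertions.

We claim that, for fixed $J$, the function $b$ vanishes on no open piece of a level of $C$ on which $e_5\neq0$. On such a piece $(z_1,z_2,z_6)$ ranges over an open set, and the perihelion of planet 6 can be rotated freely. If $b$ vanished there, Lemma \ref{lem_probe} would give $X_\Omega=0$ on an open set, so $\Omega(J,\cdot)$ would be constant on $\Z_{\delta/2}$. However, the Cauchy--Schwarz inequality gives
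\begin{equation}\label{eq_cs}
\Omega\leq\kappa J,\quad\text{with equality if and only if }V_{12}\equiv0 .
\end{equation}
Equality holds for coplanar circles and fails on a dense set. This proves the claim, and with it the third assertion.

Stratify $\{b=0\}$ in the space of $(J,z)$. The strata do not depend on $J'$, and there are countably many of them. Suppose that a connected hypersurface stratum is tangent to $X_0$ for uncountably many $J'$. By analyticity it is then tangent to $X_0$ for all $J'$. So some nonempty slice $J=\mathrm{const}$ of it is open in $\Z_{\delta/2}$, or contains a hypersurface tangent to the algebra of Lemma \ref{lem_lie} with $(i,j)=(5,6)$ and $g=\alpha_{12}(J,\cdot)$. In either case it contains an open piece of a level of $C$ on which $e_5\neq0$. This contradicts the claim.
\end{proof}

From now on $J'$ is chosen as in Lemma \ref{lem_sweep}.

\subsection{The Three-Planet Resonances}

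\begin{lemma}\label{lem_dominance}
There are $c,m_*>0$ with the following property. For each $z\in\Z_{\delta/2}$, the ellipses 3 and 4 can be deformed, keeping the first four ellipses disjoint, to a position where
\[
\widehat W_2(m)\neq0,\qquad|\widehat W_1(m)|\leq e^{-cm}|\widehat W_2(m)|
\]
for all $m\in L\mathbb{N}$ with $m\geq m_*$.
\end{lemma}

\begin{proof}
Let $Q$ be an aphelion of ellipse 2. Choose planes for ellipses 3 and 4 that contain the line from the star to $Q$, and that differ from each other and from the plane of ellipse 2. Start from circles in these planes. Move the two perihelia linearly along this line, to distances $d$ and $2d$ beyond $Q$. The ellipses stay disjoint, since ellipse 4 remains beyond ellipse 3 at both nodes.

For small $d$, each of the pairs $(2,3)$, $(2,4)$, $(3,4)$ is close to having exactly one crossing. Let $\sigma_{ij}=O(d)$ be the corresponding numbers from Lemma \ref{lem_crossing}. The speeds of planets 3 and 4 at $Q$ are different. So, if we first choose the angle between their planes small enough, then $\sigma_{34}>\sigma_{23}+\sigma_{24}$ for small $d$. By \eqref{eq_fourier}, the first term in \eqref{eq_What} then dominates $\widehat W_2(m)$, which is of order $m^{-2}e^{-m(\sigma_{23}+\sigma_{24})}$.

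Ellipses 3 and 4 stay at a distance at least $\delta/2$ from ellipse 1. So $\widehat W_1(m)$ decays exponentially at a rate independent of $d$, and it suffices to take $d$ small. The same position of ellipses 3 and 4 works, with uniform constants, for all nearby $(z_1,z_2)$. Compactness gives uniform $c$ and $m_*$.
\end{proof}

Call $r$ \emph{principal} if $r=0$, or if $r=1/(2m)$ with $m\in L\mathbb{N}$ large enough.

\begin{lemma}\label{lem_active}
For every rational $r>-\beta_2$, the set $Z_r$ is nowhere dense in $S_r$. Moreover, suppose that $r$ is principal and that $Z_r$ contains $x$ together with all nearby points obtained by varying $(z_3,z_4)$. Then $V_{12}\equiv0$ at $x$.
\end{lemma}

\begin{proof}
Fix $(J,z_1,z_2)$, and suppose that $W_r$ is constant for all $(z_3,z_4)$ in an open set. The coefficient of $e^{2im\psi}$ in $W_r$ is $\widehat W_1(m)Q_1(m)+\widehat W_2(m)Q_2(m)$, where $Q_1(m)$ and $Q_2(m)$ are the means over $t$ of
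\[
e^{2im((r+1)t+\beta_1g(t))}\qquad\text{and}\qquad e^{2im(rt-\beta_2g(t))}
\]
respectively. They do not depend on $(z_3,z_4)$. By analytic continuation and Lemma \ref{lem_dominance},
\begin{equation}\label{eq_Q}
|Q_2(m)|\leq e^{-cm}|Q_1(m)|\leq e^{-cm},\qquad m\in L\mathbb{N},\ m\geq m_* .
\end{equation}
Fix such an $m$ with $2mr\in\mathbb{Z}$, and consider the circle map $\Phi(t)=2m(rt-\beta_2g(t))$. The numbers $Q_2(\ell m)$ are the Fourier coefficients of the image of the uniform measure under $\Phi$. By \eqref{eq_Q} this image has a bounded density, so $\Phi$ has no critical point.

For $r=0$ this is absurd. For general $r$, a critical point is a point where $ds/d\theta_1=1+r/\beta_2$. Take $(z_1,z_2)$ with $V_{12}\not\equiv0$, and let $J$ decrease towards its value on the separatrix. The minimum of $ds/d\theta_1$ tends to $0$ and its maximum tends to infinity, so $\Phi$ acquires a critical point. The set of $(J,z)$ for which the pendulum rotates is connected, and the condition that $W_r$ be constant is analytic on it. This proves the first assertion.

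Finally let $r=1/(2m)$. Then $\Phi=t-\phi(t)$, with $\phi=2m\beta_2g$, is a diffeomorphism of the circle. The $L^1$ distance from the density of the image measure to $1$ is $\|\phi'\|_{L^1}$. Since the mean of $e^{i\ell(1+2m)t}$ is zero, we have $|Q_1(\ell m)|\leq c'\ell\|\phi'\|_{L^1}$. By \eqref{eq_Q},
\[
\|\phi'\|_{L^1}\leq2\sum_{\ell\geq1}|Q_2(\ell m)|\leq2c'\|\phi'\|_{L^1}\sum_{\ell\geq1}\ell e^{-c\ell m}.
\]
For large $m$ this forces $\phi'=0$, that is, $V_{12}\equiv0$.
\end{proof}

Lemmas \ref{lem_sweep} and \ref{lem_active} show that the model satisfies [A2].

\section{Proof of Theorems \ref{thm_stable} and \ref{thm_unstable}}\label{sec_proof}

\subsection{The Set Reached by Chains}

Fix a large number $E_0$. In this section we only use chains whose captured arcs have $|r|<\beta_2/2$.

\begin{proposition}\label{prop_control}
Let $U\subset\X$ be an open set meeting $S_0$, on which $|E-E_0|<1$, $|\rho|<\beta_2/2$ and $z\in\Z_\delta$. One of the following holds.
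\begin{enumerate}[(a)]
\item Some chain starting in $U$ reaches a point where $\gap\leq\delta$.
\item For some $x\in U$, the whole level $\{C=C(x)\}\subset(S^2\times S^2)^n$ lies in $\overline{\Z_\delta}$. Each of its points is approximated arbitrarily well by the $z$-component of the final point of a chain that starts in $U$ and ends in $S_0$.
\end{enumerate}
\end{proposition}

Suppose that (a) fails, and let $\R$ be the open set of final points of chains starting in $U$. We prove (b) in five steps.

\subsubsection{Step 1: free motion}

Chains preserve $E$, and $(J,I)$ is constant on free arcs. So $(J,I)$ always has a value taken at a point where $|\rho|<\beta_2/2$ and $|E-E_0|<1$. For large $E_0$ it follows that $\overline\R$ is a compact subset of $\X$.

The set $\R$ is forward invariant under $X_0$, which preserves volume. Almost every point of $\R$ is therefore recurrent, and the backward orbit of a recurrent point lies in the closure of its forward orbit. So $\overline\R$ and its interior $\widehat\R$ are invariant under $X_0$ in both directions of time.

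Let $A_r=\widehat\R\cap S_r$. By invariance, $\overline{A_r}$ coincides with $\overline\R\cap S_r$ near points where $b\neq0$.

If an admissible captured arc starts in $A_r$, then it ends in $A_r$. Indeed, extend it by two short free arcs. The resulting local diffeomorphism maps $\R$ into $\R$, and hence $\widehat\R$ into $\widehat\R$. Subdividing, we see that $A_r$ is forward invariant along every captured arc that avoids $Z_r\cup\{b=0\}$.

\subsubsection{Step 2: crossing the exceptional hypersurfaces}

Let $r$ be principal. Stratify $Z_r\cup\{b=0\}$ in $S_r$, compatibly with both sets. Let $\H$ be a small piece of a hypersurface stratum, transverse to $X_1$, and suppose that $A_r$ contains the upstream side of $\H$. We claim that an open set of orbits of $X_1$ through $\H$ lies in $A_r$ just after crossing it.

\emph{Case 1: $b$ changes sign across $\H$.} Here $X_0=X_1$ on $\H$. Since $b/I$ does not depend on $I$, the set $\{b=0\}$ is locally a hypersurface of $\X$ transverse to $X_0$. Along nearby free orbits, $\rho$ has a strict extremum on this hypersurface. So every point of $S_r$ just downstream of $\H$ lies on the free orbit of a point of $S_r$ just upstream, and the claim follows from Step 1.

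\emph{Case 2: $b$ does not change sign, and $\H\cap Z_r=\emptyset$.} Short captured arcs across $\H$ are admissible, and again Step 1 applies.

\emph{Case 3: $b$ does not change sign, and $\H\subset Z_r$.} Now $\rho$ is strictly monotone along nearby free orbits, each of which meets $S_r$ once. The field $X_0$ is not tangent to $\H$, so the free orbits through $\H$ form an analytic hypersurface $\widetilde\H\subset\X$. One side of $\widetilde\H$ lies in $\widehat\R$.

The field $N$ is transverse to $\widetilde\H$. If $b\neq0$ on $\H$, this is because $X_1$ is transverse to $\widetilde\H$. If $b=0$ on $\H$, it is because $\widetilde\H$ is tangent to $S_r$ along $\H$. Hence, wherever $b\neq0$, the field $X_1=X_0-bN$ crosses $\widetilde\H$ in one and the same direction. This is the direction in which it crosses $\H$, away from the side known to lie in $\widehat\R$.

Suppose that, for some rational $r'\neq r$, a nearby point of $\widetilde\H\cap S_{r'}$ is not in $Z_{r'}$. By Step 1 this point is in $\widehat\R$. So is the point of $\H$ on the same free orbit, and the claim follows because $\widehat\R$ is open.

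Otherwise, for every nearby rational $r'\neq r$, the hypersurface $\widetilde\H\cap S_{r'}$ of $S_{r'}$ lies in $Z_{r'}$. The latter is nowhere dense and is invariant under variations of $z_5,\ldots,z_n$. So these variations are tangent to $\widetilde\H\cap S_{r'}$ and, by density, to $\widetilde\H$. Thus $\widetilde\H=\{G(J,I,z_1,\ldots,z_4)=0\}$ with $dG\neq0$.

Since $\widetilde\H$ is tangent to $X_0$, Corollary \ref{cor_cylinder} gives $d_zG=0$ on it. Then $\H=\widetilde\H\cap S_r$ is invariant under variations of $(z_3,z_4)$, and Lemma \ref{lem_active} gives $V_{12}\equiv0$ on $\H$. By \eqref{eq_cs}, $\rho$ has a minimum along the free orbits through $\H$. This contradicts strict monotonicity, and the claim is proved.

\subsubsection{Step 3: captured motion}

Let $r$ be principal. By Sard's theorem, almost every orbit of $X_1$ in $S_r$ meets $Z_r\cup\{b=0\}$ only along hypersurface strata, and transversally. Take any nonempty open subset of $A_r$ and a small $t>0$. Apply Steps 1 and 2 at finitely many crossings, shrinking the open set each time. We find a point of it whose image under $e^{tX_1}$ lies in $\overline{A_r}$. So the compact set $\overline{A_r}$ is forward invariant under $X_1$.

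On $S_r$ the function $\ell=J+(r+\beta_2)I$ is annihilated by $X_0$ and $N$, and $(\ell,z)$ are coordinates. Since $NE=0$, in these coordinates $X_1$ is the Hamiltonian vector field, with respect to $z$, of the restriction of $E$ to $S_r$. So $X_1$ preserves a smooth volume. As in Step 1, recurrence shows that $\overline{A_r}$ is invariant in both directions of time.

\subsubsection{Step 4: invariance under $N$}

We use Bony's theorem \cite{Bon}: a closed set is invariant under the local flow of a smooth vector field $X$ if $X\phi(x)=0$ whenever the restriction of a smooth function $\phi$ to the set has a local maximum at $x$.

Work near a point of $S_0$ where $b\neq0$, and let $\phi|_{\overline\R}$ have a local maximum at $x$. The free orbit of $x$ crosses $S_0$, and hence infinitely many principal surfaces $S_r$, at times $t_k$ that have a finite limit. The restriction of $\phi\circ e^{-t_kX_0}$ to $\overline\R$ has a local maximum at $e^{t_kX_0}x$. By Steps 1 and 3, the orbits of $X_0$ and $X_1$ through this point lie in $\overline\R$. So both fields annihilate $\phi\circ e^{-t_kX_0}$ there, and therefore so does $N$.

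The function
\[
t\longmapsto d\phi_x\big(De^{-tX_0}N(e^{tX_0}x)\big)
\]
is analytic and vanishes at every $t_k$. It thus vanishes at $t=0$. Hence $\overline\R$ is locally invariant under $N$.

By \eqref{eq_rank} and Chow's theorem, we conclude the following. If $y\in\overline{A_0}\setminus\S$ and $b(y)\neq0$, then $\overline{A_0}$ contains a neighbourhood of $y$ in its level of $(E,C)$ in $S_0$. The same holds for every $y\in\overline{A_0}\setminus(\S\cup\T)$. Indeed, the orbit of $X_1$ through such a point leaves $\{b=0\}$ at arbitrarily small times, since otherwise it would be a free orbit, and Step 3 applies.

\subsubsection{Step 5: conclusion}

The set $\S\cup\T$ is defined by conditions on $(J,z)$, so it has codimension at least two in $S_0$. By Sard's theorem we can choose $x\in U\cap S_0$ whose level of $(E,C)$ in $S_0$ is regular and meets $\S\cup\T$ in codimension at least two. Let $\mathcal{M}$ be the connected component of $x$ in this level. Then $\mathcal{M}\setminus(\S\cup\T)$ is connected and dense in $\mathcal{M}$. Its intersection with $\overline{A_0}$ is nonempty and closed, and it is open by Step 4. So $\mathcal{M}\subset\overline{A_0}$.

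On $S_0$, the energy $E$ is an increasing function of $J$. So $\mathcal{M}$ projects diffeomorphically onto a component of $\{C=C(x)\}\cap\Z_{\delta/2}$. This component lies in $\overline{\Z_\delta}$, and hence it is open and closed in the level of $C$. As the level is connected, the two coincide. Finally, $\R\cap S_0$ is dense in $A_0$, because $\R$ is dense in $\widehat\R$ and forward invariant under $X_0$. This proves Proposition \ref{prop_control}.

\subsection{End of the Proofs}

In both theorems we first change the semimajor axes slightly, as in Section \ref{sec_model}. By [B2] we can arrange that the Keplerian motion of the mean longitudes is $\eta/2$-dense in $\mathbb{T}^n$ within a time independent of $\mu$. During such a time the ellipses move by $o(1)$. Prescribed mean longitudes can therefore be attained by shifting the relevant times by bounded amounts, and it is enough to prescribe $z$.

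\begin{proof}[Proof of Theorem \ref{thm_stable}]
Let $z^0,\ldots,z^k$ be the ellipses of $P_0,\ldots,P_k$. By compactness there is $\delta>0$ such that, for all nearby values of $a$ and $C$, the level of $C$ lies in $\Z_\delta$. Since $C$ is a submersion at each $z^i$, all these levels pass close to each $z^i$.

Take a small open set $U$ as in Proposition \ref{prop_control}, lying over a neighbourhood of $z^0$. Chains preserve $C$, so (a) is impossible. By (b), a chain from $U$ ends at a point of $S_0$ close to $z^1$. The final points of nearby chains form an open set to which the proposition applies again. After $k$ steps we obtain a chain that passes close to $z^0,\ldots,z^k$ in turn.

Theorem \ref{thm_shadow} provides a coupling $M$ for this chain, and Proposition \ref{prop_nf} provides the corresponding system \eqref{eq_system}. For all small $\mu$ we get a solution of \eqref{eq_ham} that shadows the chain. The duration of the chain in the time $\tau=\mu t$ does not depend on $\mu$.
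\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_unstable}]
Take $\delta<\eta/2$ smaller than $\gap(P_0)$, which is at most the gap of circular orbits with the same semimajor axes. The level of $C$ containing $P_0$ is connected and is not nested everywhere. So it contains a point with $0<\gap<\delta$. The orbits at this point are not all circular, so $C$ is a submersion there. Hence, for all nearby values of $a$ and $C$, the level of $C$ contains a point with $\gap<\delta$.

For a small open set $U$ lying over a neighbourhood of the ellipses of $P_0$, alternative (b) is therefore impossible. So some chain from $U$ reaches $\gap\leq\delta$, and we shadow it as above.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_amd}]
AMD-unstable states are not secularly stable, by Theorem \ref{thm_unstable}. For the converse, since $C$ is conserved, it suffices to recall why $\Lambda$ varies by $o(1)$ over times $T/\mu$ while the gap is bounded below. Any limit of the curves $\tau\mapsto\Lambda(\tau/\mu)$ is Lipschitz. As in Lemma \ref{lem_limit}, for almost every $\tau$ its derivative $\dot\Lambda$ lies in the span of the integer vectors $k$ with $k\cdot h'(\Lambda)=0$, and $k\cdot h''\dot\Lambda=0$ for each such $k$. Since $h''$ is definite, $\dot\Lambda=0$.
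\end{proof}

\end{document}
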